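\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{conjecture}{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\ddb}{\sqrt{-1}\,\partial\overline{\partial}}
\D\endinput\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{conjecture}{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
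\newcommand{\PP}{\mathbb{P}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\ddb}{\sqrt{-1}\,\partial\overline{\partial}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ini}{in}

\begin{document}
\title[Rational curves and positive Ricci curvature]{On the existence of rational curves in complete K\"ahler manifolds with positive Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary 32Q10, 53C55; Secondary 14J45, 32V20.}
\keywords{Yau's compactification conjecture, positive Ricci curvature, dimension estimate, rational curves, Sasakian manifold.}

\begin{abstract}
Yau's compactification conjecture, the Ricci curvature counterpart of his uniformization conjecture, was recently disproved. We show that it survives along the leaves of a foliation, in every dimension, and we prove a noncompact version of Mori's theorem. Every complete noncompact K\"ahler manifold with positive Ricci curvature has a singular foliation of positive rank whose general leaves are closed and are bimeromorphic to open subsets of uniruled projective manifolds. If the manifold is weakly pseudoconvex, these open subsets are Zariski open, and rational curves of uniformly bounded Ricci area pass through a dense set of points. No curvature bound, volume growth condition or topological hypothesis is assumed.
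\end{abstract}
\maketitle

\section{Introduction}

S.-T. Yau (\cite{y2}) posed three problems on the function theory of a complete noncompact K\"ahler manifold with nonnegative bisectional curvature. The first asks for the sharp dimension estimate for holomorphic functions of polynomial growth. It was settled by Ni (\cite{n}) and Chen--Fu--Yin--Zhu (\cite{cfyz}), and Chang, Han and Lin (\cite{chl}) obtained its CR analogue on Sasakian manifolds. The second, the finite generation of the ring of these functions, was proved by G. Liu (\cite{l1}). The third is the uniformization conjecture, that positive bisectional curvature forces the manifold to be $\C^n$. Datar, Pingali and Seshadri (\cite{dps}) confirmed it for surfaces of positive sectional curvature, and a proof in general is given in the recent preprint \cite{oa}.

Far less is known when only the Ricci curvature is positive. A compact K\"ahler manifold of this kind is projective by Kodaira's theorem, and it is covered by rational curves by Mori's theorem (\cite{mo}). For the noncompact case, Yau (\cite[Problem 71]{y2}) proposed an analogue of the first fact.

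\begin{conjecture}\label{conj}
A complete K\"ahler manifold with positive Ricci curvature is biholomorphic to a Zariski open subset of a compact K\"ahler manifold.
\end{conjecture}

Mok (\cite{mok}) proved this under maximal volume growth, quadratic curvature decay and finiteness of the top Ricci integral. To (\cite{to}) treated other growth conditions under topological hypotheses, and Liu (\cite{l2}) removed the integral condition from Mok's theorem. All of these results require control of the geometry at infinity. Indeed, Liu and Zhu (\cite{lz}) have now shown that Conjecture \ref{conj} is false. Their example is the Stein threefold
\[
\{Z_1^2+Z_2^2+Z_3^2=\sin w\}\subset\C^4,
\]
which has infinite third Betti number and infinite top Ricci integral.

This threefold is not algebraic, but it is a family of affine quadrics and is swept out by affine lines. We prove that such a structure is always present, with the rational curves that Mori's theorem suggests.

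An irreducible closed analytic curve will be called \emph{planar} if its normalization is an open subset of $\PP^1$, and \emph{rational} if this subset has finite complement. A complex manifold is \emph{weakly pseudoconvex} if it has a smooth plurisubharmonic exhaustion function. Stein manifolds and holomorphically convex manifolds have this property. The Ricci form $\rho$ is normalized to represent $2\pi c_1$. Our main theorem is the following.

\begin{theorem}\label{TA}
Let $M$ be a connected complete noncompact K\"ahler manifold of dimension $n\geq2$ with $\rho>0$. Then $M$ has a singular holomorphic foliation of some rank $f$, $1\leq f\leq n$, with the following properties. The leaf through each point of a dense open set lies in a closed irreducible subvariety $F\subset M$ of dimension $f$, and $F$ has a dense Zariski open subset $F^\circ$ such that:
\begin{enumerate}
\item[(i)] $F^\circ$ is biholomorphic to an open subset of a uniruled projective manifold $\overline F$. Holomorphic functions of polynomial growth on $M$ restrict to rational functions on $\overline F$, and $\int_F\rho^f<\infty$.
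\item[(ii)] Every point of $F^\circ$ lies on a planar curve $C\subset F$ with
\[
\frac1{2\pi}\int_C\rho\leq2n+1.
\]
\item[(iii)] If $M$ is weakly pseudoconvex, then $F^\circ$ can be chosen to be an affine Zariski open subset of $\overline F$, and the curves in \textup{(ii)} are rational.
\end{enumerate}
\end{theorem}

\begin{remark}
1. For weakly pseudoconvex $M$ we obtain a dichotomy. Either $\int_M\rho^n<\infty$ and the complement of a hypersurface in $M$ is a uniruled affine variety, or $M$ is foliated by lower-dimensional subvarieties of this type. In particular, the second alternative holds whenever $\int_M\rho^n=\infty$, as in the example of \cite{lz}.

2. Let $S$ be a complete Sasakian $(2n+1)$-manifold with positive pseudohermitian Ricci curvature, and suppose that some Reeb orbit is unbounded, as in the Heisenberg group. The Reeb flow is then a closed subgroup $\mathbb R$ of the isometry group, so it acts freely and properly. The quotient is a complete K\"ahler manifold with positive Ricci curvature. It is noncompact because its K\"ahler form is exact. Thus Theorem \ref{TA} describes the transverse holomorphic structure of $S$, and the CR holomorphic functions studied in \cite{chl} are rational along the leaves.

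3. Without pseudoconvexity we do not control the size of $\overline F\setminus F^\circ$. In (iii) we do not bound the number of punctures of $C$, so we do not claim that $M$ contains entire curves.
\end{remark}

As in \cite{mok}, we work with pluri-anticanonical sections, and as in \cite{d2} and \cite{dps} we form a ring of them by an integral growth condition. The earlier arguments begin by bounding the dimensions of the graded pieces of the ring. We have no such bound, and we exploit its failure instead: sections of very high vanishing order cut out the leaves, and the dimension estimate then holds on each leaf. The differentiation argument used here comes from Ein--K\"uchle--Lazarsfeld (\cite{ekl}); for related foliations of projective manifolds see \cite{hk}. Uniruledness follows from an iteration modeled on the proofs of invariance of plurigenera by Siu and P\u aun (\cite{siu}, \cite{pa}). Part (iii) uses the $L^p$ extension method of Berndtsson--P\u aun (\cite{bp}), which was applied to the boundaries of pseudoconvex domains in \cite{nzz}.

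Section 2 collects the analytic tools and defines the ring. Section 3 constructs the foliation and proves the dimension estimate on its leaves. Section 4 gives the leaves their algebraic structure. Section 5 produces the rational curves and completes the proof of Theorem \ref{TA}. The Appendix proves the extension inequality used in Sections 4 and 5.

\section{Preliminaries}

A \emph{general} point is a point outside a proper closed analytic subset. For a volume form $\nu=e^{-\phi}|dz|^2$ we put $\Ric\nu=\ddb\phi$. We use freely that the complement of a hypersurface in a Stein manifold is Stein, and that locally square integrable holomorphic functions extend across analytic subsets.

We recall two $L^2$ theorems. The first is H\"ormander's estimate (\cite{d1}). Let $X$ admit a complete K\"ahler metric, and let $E$ be a Hermitian line bundle with curvature $\Theta>0$. Then each $\overline\partial$-closed $E$-valued $(n,1)$-form $\gamma$ with $\int|\gamma|^2_\Theta<\infty$ equals $\overline\partial v$ for some $v$ with $\int|v|^2\leq\int|\gamma|_\Theta^2$. The second is the following form of the Ohsawa--Takegoshi theorem.

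\begin{proposition}[\cite{oh}, {\cite[Theorem 2.8]{d3}}]\label{POT}
Let $Y$ be a closed submanifold of codimension $b\geq1$ in a Stein manifold $X$. Let $\Psi\leq0$ be smooth off $Y$, and locally of the form $c\log\sum|a_i|^2$ plus a smooth function, with $a_i$ holomorphic. Assume that $\Psi-b\log\operatorname{dist}(\cdot,Y)^2$ is locally bounded near $Y$. Let $E$ be a smooth Hermitian line bundle whose curvature satisfies $\Theta+t\ddb\Psi\geq0$ for $1\leq t\leq1+\delta$. Then every holomorphic section $g$ of $K_X\otimes E$ over $Y$ with
\[
\|g\|^2:=\lim_{t\to-\infty}\int_{\{t<\Psi<t+1\}}|g|^2e^{-\Psi}<\infty
\]
has a holomorphic extension $G$ with $\int_X|G|^2\leq C(\delta)\|g\|^2$. Here the limit is taken locally on $Y$, using any continuous extension of $g$, and defines a measure on $Y$.
\end{proposition}

We mostly apply it in the following setting. Let $a:X\to\C^r$ be holomorphic and vanish to order $j$ along $Y$. Its terms of degree $j$ define a map $A$ from the normal bundle of $Y$ to $\C^r$. We say that $a$ \emph{cuts out $Y$ with order $j$} if $A$ vanishes only on the zero section. In coordinates $(w,y)$ with $Y=\{w=0\}$, a volume form $\nu=e^{-\phi}|dw\wedge dy|^2$ induces the volume form
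\[
\nu_Y=e^{-\phi(0,y)}\Big(\int_{\C^b}e^{-|A(y,\xi)|^2}|d\xi|^2\Big)|dy|^2
\]
on $Y$, which does not depend on the coordinates. The next statement is proved in the Appendix.

\begin{proposition}\label{PE}
Suppose that $X$ is Stein, that $a$ cuts out $Y$ with order $j$, and that $\nu$ is smooth with $\Ric\nu\geq0$. Then $\Ric\nu_Y\geq0$. Moreover, for $p=1$ or $2$, every $g\in\mathcal O(Y)$ with $\int_Y|g|^p\nu_Y<\infty$ extends to some $G\in\mathcal O(X)$ with
\[
\int_X|G|^p(1+|a|^2)^{-(b+1)/j}\,\nu\leq C(b,j)\int_Y|g|^p\nu_Y.
\]
\end{proposition}

From now on $M$ is as in Theorem \ref{TA}. Let $L=K_M^{-1}$. Its natural metric $|\cdot|$ has curvature $\rho$. Let $B(r)$ be the geodesic ball about a fixed point and $v(r)$ its volume. Then $v(r)\geq cr$ for $r\geq1$ (\cite{y1}). Every nonnegative subharmonic function $w$ satisfies the mean value inequality (\cite{ls})
\begin{equation}\label{mv}
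\sup_{B(r/2)}w\leq\frac{C}{v(r)}\int_{B(r)}w\,dV.
\end{equation}

We call a function $u$ \emph{small} if the averages of $u_+=\max(u,0)$ over $B(r)$, $r\geq1$, are bounded. Sums, maxima and positive multiples of small functions are small. So is $\log g$ for $0\leq g\in L^1(M)$. Hence the spaces
\[
R_m=\{s\in H^0(M,mL):\log|s|\text{ is small}\}
\]
form a graded integral domain $R=\bigoplus_mR_m$.

For a finite family $V\subset R_m$ put $|V|^2=\sum_{s\in V}|s|^2$. The family $VV'$ of all products satisfies $|VV'|=|V||V'|$. A \emph{weight of degree $d$} is a function
\[
u=\sum_it_i\log|V_i|^2,\qquad t_i>0,\quad V_i\subset R_{m_i},\quad\sum_it_im_i=d,
\]
where the sum is finite. Weights are small and locally bounded above.

\begin{lemma}\label{L21}
Let $u$ be small and locally bounded above. Let $s$ be a holomorphic section of $mL$ outside a proper analytic subset, with $\int|s|^2e^{-u}dV<\infty$. Then $s\in R_m$. If $m=0$, then $s=0$.
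\end{lemma}

\begin{proof}
The section is locally square integrable, so it extends. The function $\log|s|^2=u+\log(|s|^2e^{-u})$ is small. If $m=0$, the subharmonic function
\[
(\log|s|^2+\log v(r))_+\leq u_++v(r)|s|^2e^{-u}
\]
has average over $B(r)$ bounded independently of $r$. By \eqref{mv}, $|s|^2\leq C/v(r)$ on $B(r/2)$. Let $r\to\infty$.
\end{proof}

\begin{lemma}\label{L22}
\textup{(a)} Given finitely many points and an order $k$, for all large $m$ the $L^2$ sections of $mL$ realize all $k$-jets at these points. Such sections belong to $R_m$.

\textup{(b)} Let $u$ be a weight of degree $d<m+1$, and let $q$ be an isolated point of $\{u=-\infty\}$. For each germ $g$ of a section of $mL$ at $q$, there is $s\in R_m$ such that $|s-g|^2e^{-u}$ is integrable near $q$. If $d<1$, then $e^{-u}$ is integrable near $q$.

\textup{(c)} There are finite families $V_m\subset R_m$ such that $\frac1m\log|V_m|^2\to0$ locally uniformly.

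\textup{(d)} If $h$ is holomorphic of polynomial growth and $\tau$ is an $L^2$ section of $mL$, then $h\tau^k\in R$ for large $k$.
\end{lemma}

\begin{proof}
View sections of $mL$ as $n$-forms with values in $(m+1)L$. Part (a) is the usual application of H\"ormander's estimate, with compactly supported logarithmic poles whose curvature is absorbed by $m\rho$.

For (b), take a cutoff function $\chi$ equal to $1$ near $q$, whose support contains no other pole of $u$. The smooth functions $u_\delta=\sum t_i\log(|V_i|^2+\delta)$ satisfy $\ddb u_\delta\geq-d\rho$. Solve $\overline\partial v=\overline\partial(\chi g)$ with the weights $u_\delta$ and let $\delta\to0$. This gives a solution with $\int|v|^2e^{-u}dV<\infty$. Then $s=\chi g-v$ satisfies $\int|s|^2e^{-u_+}dV<\infty$, so $s\in R_m$ by Lemma \ref{L21}. If $d<1$, take $m=0$ and $g=1$. The same lemma gives $s=0$, so $e^{-u}$ is integrable near $q$.

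For (c), let $B_m(q)=\sup\{|s(q)|^2:\int|s|^2dV\leq1\}$. The mean value inequality on small coordinate balls gives $B_m\leq e^{o(m)}$, locally uniformly. Since $\rho>0$, there is a local frame $e$ of $L$ with $|e(q)|=1$ and $|e|\leq1$ near $q$. Cutting off $e^m$ and correcting it as in (a) gives $B_m\geq c>0$ for large $m$, locally uniformly. By Dini's theorem, we can take $V_m$ to be a large finite part of an orthonormal basis.

For (d), if $k$ is large, then $\log_+|h\tau^k|\leq\frac k2|h|^{2/k}|\tau|^2\leq Cr|\tau|^2$ on $B(r)$. Now use $v(r)\geq cr$.
\end{proof}

\section{Dimension Estimates Along a Foliation}

The spaces $R_m$ may be infinite dimensional. In this section we find subvarieties on which their restrictions have polynomial growth in $m$.

\begin{proposition}\label{PF}
There is a singular holomorphic foliation on $M$, of rank $f\geq1$ and codimension $b=n-f$, with the following property. Let $\Lambda>0$. For $q$ in a dense open set, the leaf through $q$ lies in a closed irreducible subvariety $F$ of dimension $f$, smooth at $q$, such that:
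\begin{enumerate}
\item[(a)] $\dim_\C R_m|_F\leq Cm^f$ for all $m\geq1$;
\item[(b)] there are $b$ elements of some $R_m$ which vanish on $F$ and have independent differentials at $q$;
\item[(c)] if $b\geq1$, there are $m\geq1$, $j\geq\Lambda m$ and a finite family $\fa\subset R_m$ which vanishes to order $j$ along $F$ and cuts out $F$ with order $j$ near $q$.
\end{enumerate}
\end{proposition}

We let the point at which a section vanishes move. Choose a family $\sigma=(\sigma_0,\dots,\sigma_n)\subset R_{m_0}$ such that the functions $x_i=\sigma_i/\sigma_0$ are coordinates at general points. The derivations $\partial_i=\partial/\partial x_i$ act on the field $\K$ of meromorphic functions on $M$. Put $E_m=\K\otimes_\C R_m$. We view its elements as meromorphic sections
\[
s(p,q)=\sum_i c_i(p)s_i(q),\qquad c_i\in\K,\quad s_i\in R_m,
\]
on $M\times M$. Differentiation in the variable $p$ preserves $E_m$. It lowers the order of vanishing $\ord_\Delta$ along the diagonal $\Delta$ by at most one. The requirement $\ord_\Delta s\geq j$ imposes at most $j^n$ conditions, linear over $\K$.

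For an integer $\lambda\geq1$, let $\Z_\lambda\subset M\times M$ be the intersection of the zero divisors of all nonzero $s\in E_m$, $m\geq1$, with $\ord_\Delta s\geq\lambda m$. If there are none, put $\Z_\lambda=M\times M$. These analytic sets contain $\Delta$ and increase with $\lambda$. Among all their irreducible components containing $\Delta$, choose one of maximal dimension. Call it $\Z\subset\Z_{\lambda_0}$, and write $\dim\Z=n+f$ and $b=n-f$. By maximality, $\Z$ is a component of $\Z_\lambda$ for every $\lambda\geq\lambda_0$. Put
\[
\Z_p=\{q:(p,q)\in\Z\},\qquad E_m^j=\{s\in E_m:\ord_\Z s\geq j\}.
\]

Since $\Z\supset\Delta$, both projections of $\Z$ are submersions at general points. Using the second one, we renumber so that $\partial_1,\dots,\partial_b$ span the normal space of $\Z$ at general points. Then $s\in E_m^j$ if and only if $\partial^\alpha s|_\Z=0$ for all $\alpha\in\mathbb N^b$ with $|\alpha|<j$. For such $s$, the leading form is
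\[
\ini_j(s)=\sum_{|\alpha|=j}\frac{\partial^\alpha s|_\Z}{\alpha!}\,\xi^\alpha,
\qquad\text{and}\qquad
\ini_{j-1}(\partial_is)=\frac{\partial}{\partial\xi_i}\ini_j(s).
\]
After a meromorphic trivialization of $L$, its coefficients lie in the field $\F$ of meromorphic functions on $\Z$.

If $\ord_\Delta s\geq\lambda_0m+j$, then all derivatives of $s$ of order at most $j$ vanish on $\Z$. So $s\in E_m^j$. This has two consequences. First,
\begin{equation}\label{jets}
\dim_\K E_m/E_m^j\leq(\lambda_0m+j)^n.
\end{equation}
Second, $\Z_{\lambda_0+\lambda}$ is locally a finite intersection. Taking powers to equalize degrees, we obtain:
\begin{equation}\label{cut}
\begin{gathered}
\text{for each $\lambda$, some finite family in some $E_m^{\lambda m}$}\\
\text{has zero set $\Z$ near general points of $\Z$.}
\end{gathered}
\end{equation}

We also need a specialization principle. Let $\Z$ be smooth at $(p,q)$, and let its first projection be a submersion there.

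\smallskip
\noindent(S) \emph{If elements of $R_m$ are independent over $\C$ modulo sections vanishing to order $j$ along $\Z_p$ near $q$, then they are independent over $\K$ modulo $E_m^j$.}
\smallskip

Indeed, a relation over $\K$ gives relations over $\C$ at general points $p'$ near $p$. Normalize them and let $p'\to p$.

\begin{lemma}\label{L31}
We have $f\geq1$.
\end{lemma}

\begin{proof}
Otherwise $\Z=\Delta$. By \eqref{cut}, some finite family $\fa\subset R_m$ has an isolated zero $q$ of order at least $2nm$. The weight $u=\frac1{2m}\log|\fa|^2$ has degree $\frac12$, and $e^{-u}$ is not integrable near $q$. This contradicts Lemma \ref{L22}(b).
\end{proof}

\begin{lemma}\label{L32}
For some $m_1$ there are $w_1,\dots,w_b\in E_{m_1}^1$ whose linear leading forms are independent over $\F$.
\end{lemma}

\begin{proof}
Choose a maximal family $w_1,\dots,w_r$ in $\bigcup_mE_m^1$ with independent linear leading forms. Suppose $r<b$. After renumbering, $\det(\partial_iw_k)_{i,k\leq r}$ does not vanish identically on $\Z$. Let $Ds$ be the Jacobian determinant of $(w_1,\dots,w_r,s)$ with respect to $\partial_1,\dots,\partial_{r+1}$. By maximality, $D$ maps $\bigcup_mE_m^1$ to itself. In a local frame of $L$, the operator $D$ is a vector field which is not tangent to $\Z$ at general points. Hence all elements of $\bigcup_mE_m^1$ vanish along the flow lines of $D$ leaving $\Z$. This contradicts \eqref{cut}. So $r=b$. Finally, multiply by nonzero elements of $R$ to equalize the degrees.
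\end{proof}

\begin{lemma}\label{L33}
We have $\dim_\K E_m/E_m^1\leq Cm^f$ for all $m\geq1$.
\end{lemma}

\begin{proof}
Let $s_1,\dots,s_N\in E_m$ be independent modulo $E_m^1$, and fix $0\neq e\in R_{m_1}$. Consider the products $s_iw^\alpha e^{m-|\alpha|}$ with $|\alpha|\leq m$. They lie in $E_{m+mm_1}$. Their leading forms show that they are independent modulo sections of order at least $m+1$ along $\Z$. By \eqref{jets},
\[
N\binom{m+b}{b}\leq(\lambda_0m(1+m_1)+m+1)^n.\qedhere
\]
\end{proof}

The next lemma strengthens \eqref{cut}. It will let us extend sections from a leaf at an arbitrarily small cost in degree.

\begin{lemma}\label{L34}
Let $b\geq1$, and let $\Lambda$ be a positive integer. There are $m\geq1$, $j\geq\Lambda m$ and a finite family in $E_m^j$ whose leading forms $\ini_j$ have no common zero in $\overline\F^{\,b}\setminus\{0\}$.
\end{lemma}

\begin{proof}
Consider all forms $\ini_j(s)$ with $s\in E_m^j$, $m\geq1$ and $j\geq2\Lambda m$. If they have no nontrivial common zero, then finitely many of them have none. Take powers so that these have the same large $j$. Then multiply by nonzero elements of $R$ so that they all have degree $\lfloor j/\Lambda\rfloor$. This gives the lemma. So suppose that all these forms vanish at some $\xi_0\neq0$.

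For $s\in E_m^j$, the derivatives of $\ini_j(s)$ of order at most $j-2\Lambda m$ then vanish at $\xi_0$. Choose linear coordinates in which $\xi_0$ is the first basis vector. Then $\ini_j(s)$ has degree less than $2\Lambda m$ in the first variable. This is trivially true also for $j<2\Lambda m$. Let $r_j$ be the dimension of the $\F$-span of $\ini_j(E_m^j)$. For every positive integer $\lambda$ we get
\[
\sum_{j<\lambda m}r_j\leq2\Lambda m(\lambda m)^{b-1}.
\]
A form in $\ini_j(E_m^j)$ is determined by a suitable set of $r_j$ of its coefficients $\partial^\alpha s|_\Z$. These coefficients lie in $E_m/E_m^1$. Lemma \ref{L33} therefore gives
\begin{equation}\label{upper}
\dim_\K E_m/E_m^{\lambda m}\leq C\Lambda\lambda^{b-1}m^n,
\end{equation}
with $C$ independent of $\lambda$ and $m$.

We now prove a lower bound. Fix $\lambda$. By \eqref{cut}, at a general point $(p,q)\in\Z$ there is a finite family $\fa\subset R_l$ which vanishes to order $3\lambda l$ along $\Z_p$ and has zero set $\Z_p$ near $q$. Choose linear combinations $y_1,\dots,y_f$ of $\sigma_0,\dots,\sigma_n$ which vanish at $q$ and, in a local frame, are coordinates on $\Z_p$. Complete them to local coordinates $(w,y)$ with $\Z_p=\{w=0\}$. The function
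\[
u=\frac{m}{m_0l}\log\big(|\fa|^{2m_0}+|y|^{2l}\big)
\]
is a weight of degree $m$ with an isolated pole at $q$. Near $q$ it satisfies
\[
u\leq m\log\big(|w|^{6\lambda}+|y|^{2/m_0}\big)+C.
\]
The right side is invariant under rotation of each coordinate. So if $|g|^2e^{-u}$ is integrable near $q$, each monomial $w^\alpha y^\beta$ occurring in the holomorphic germ $g$ satisfies
\[
\frac{|\alpha|+b}{3\lambda}+m_0(|\beta|+f)>m.
\]
For large $m$ this excludes all monomials with $|\alpha|<\lambda m$ and $|\beta|\leq m/(3m_0)$. By Lemma \ref{L22}(b), elements of $R_m$ take arbitrary coefficients at these monomials. Principle (S) now gives
\[
\dim_\K E_m/E_m^{\lambda m}\geq c(n,m_0)\lambda^bm^n
\]
for large $m$. For large $\lambda$ this contradicts \eqref{upper}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{PF}]
For a general $(p,q)\in\Z$, let $F$ be the irreducible component of $\Z_p$ through $q$. Part (a) follows from Lemma \ref{L33} and (S). Parts (b) and (c) follow by evaluating the families of Lemmas \ref{L32} and \ref{L34} at $p$. The points $q$ obtained in this way contain a dense open set.

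It remains to see that these subvarieties define a foliation. This is trivial if $b=0$. Otherwise take $\fa\subset E_m^j$ from Lemma \ref{L34} with $j\geq\lambda_0m$. Choose a finite dimensional space $V\subset R_m$ with $\fa\subset\K\otimes V$. Put $V_q=\{s\in V:\ord_qs\geq j\}$. By Cramer's rule, for general $q$ each element of $V_q$ is the value at $p=q$ of some $s\in\K\otimes V$ with $\ord_\Delta s\geq j$. Hence $V_q$ vanishes on $\Z_q$.

For general $(p,q)\in\Z$, the family $\fa(p,\cdot)$ lies in $V_q$ and has zero set $\Z_p$ near $q$. So $\Z_q\subset\Z_p$ near $q$. These germs are equal, because $\Z_p$ is smooth of dimension $f$ and $\dim_q\Z_q\geq f$. Their tangent space at $q$ is the common zero set of the Taylor terms of degree $j$ of the elements of $V_q$. It is therefore independent of $p$ and meromorphic in $q$. The resulting distribution has the slices $\Z_p$ as integral manifolds, so it is a foliation.
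\end{proof}

\section{The Algebraic Structure of the Leaves}

Put $\epsilon=\frac1{3(2n+1)}$. Fix $F$ and $q$ as in Proposition \ref{PF}, with $\Lambda=(n+1)/\epsilon$. By part (b) of that proposition and Lemma \ref{L22}(a), we may choose a new family $\sigma=(\sigma_0,\dots,\sigma_n)\subset R_{m_0}$ such that $\sigma_0(q)\neq0$ and the ratios $\sigma_i/\sigma_0$ are coordinates
\[
x=(w,y)=(w_1,\dots,w_b,y_1,\dots,y_f)
\]
at $q$, with $w=0$ on $F$. Let $\C(F)$ be the field of quotients $s|_F/s'|_F$, where $s,s'\in R_m$ for some $m$.

\begin{lemma}\label{L41}
The field $\C(F)$ is a finite extension of $\C(y)$. If $\overline F$ is a smooth projective model of it, the natural map $F\dashrightarrow\overline F$ is an open embedding outside a proper analytic subset. Holomorphic functions of polynomial growth on $M$ restrict to elements of $\C(F)$.
\end{lemma}

\begin{proof}
We use Siegel's argument. Suppose that $g=s/s'\in\C(F)$, with $s,s'\in R_m$, has degree at least $e$ over $\C(y)$. Consider the functions $y^\alpha g^i$ with $|\alpha|\leq k$ and $i<e$. Multiplied by $\sigma_0^ks'^e$, they are independent elements of $R_{km_0+em}|_F$. So
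\[
e\binom{k+f}{f}\leq C(km_0+em)^f.
\]
Letting $k\to\infty$ bounds $e$ independently of $g$. The primitive element theorem gives the first assertion.

The map $F\dashrightarrow\overline F$ is a local biholomorphism outside a proper analytic subset. Given two points of this locus, Lemma \ref{L22}(a) provides an element of $\C(F)$ which is holomorphic at both and takes different values there. So the two points have different images. The last assertion follows from Lemma \ref{L22}(d), with $\tau(q)\neq0$.
\end{proof}

\begin{proposition}\label{PZ}
If $M$ is weakly pseudoconvex, then the complement of a hypersurface in $F$ is mapped biholomorphically onto an affine Zariski open subset of $\overline F$.
\end{proposition}

\begin{proof}
Let $\Phi$ be a smooth plurisubharmonic exhaustion of $M$. For $0\neq s\in R_m$ with $m\geq1$, the function $\Phi+|s|^{-2}$ is a strictly plurisubharmonic exhaustion of $\{s\neq0\}$. So this set is Stein.

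\emph{Step 1. There is $\tau\in R$ with $\tau=\sigma_0^{n+2}\,dw\wedge dy$ at the points of $F$.} By Lemma \ref{L41}, $y$ has finite degree on $F$. Hence
\[
\int_F(1+|y|^2)^{-f-1}|dy|^2<\infty.
\]
Work on the Stein manifold $\{\sigma_0\neq0,\ dw\wedge dy\neq0\}$. Apply Proposition \ref{PE} with $p=2$, $a=w$, $g=1$ and $\nu=(1+|y|^2)^{-f-1}|dw\wedge dy|^2$. If $b=0$, simply take $G=1$. Put $\Omega=G\,dw\wedge dy$ and $\tau=\sigma_0^{n+2}\Omega$. Then $\int|\tau|^2|\sigma|^{-2(n+2)}dV<\infty$. By Lemma \ref{L21}, $\tau\in R$.

\emph{Step 2. An affine model.} Write $\C(F)=\C(y,z)$, where $z$ has a monic minimal polynomial $P\in\C[y][z]$ with discriminant $Q(y)$. The variety
\[
W=\{(y,z):P(y,z)=0,\ Q(y)\neq0\}
\]
is smooth, affine and connected, and $y$ gives local coordinates on it. Let $\theta\in R$ be the product of $\sigma_0\tau$, a denominator of $z$ and a numerator of $Q(y)$. Then $\theta|_F\neq0$. On the Stein manifold $U=\{\theta\neq0\}$, the form $\Omega$ has no zeros. By Step 1, $F'=F\cap U$ is smooth, and $dw\wedge dy\neq0$ along it. As in Lemma \ref{L41}, $(y,z)$ identifies $F'$ with an open subset of $W$.

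Fix a large integer $N$, depending only on $P$. Let $\mathcal H$ be the space of all $H\in\mathcal O(U)$ with
\[
\int_U|H|\,(1+|w|^2+|y|^2)^{-N-n}|\Omega|^2<\infty.
\]
For $H\in\mathcal H$, the section $s=H\tau^2\sigma_0^{2N-4}$ satisfies $\int|s|\,|\sigma|^{-2(N+n)}dV<\infty$. So $s$ is locally integrable on $M$, and has at most simple poles along $\{\theta=0\}$. Hence $\theta s$ is holomorphic on $M$, and $\log|\theta s|$ is small. Thus $\theta s\in R_l$, with $l$ independent of $H$. By Proposition \ref{PF}(a), $\mathcal H|_{F'}$ is a finite dimensional space of rational functions on $W$. All of them are regular on the complement $W'$ of some hypersurface in $W$.

\emph{Step 3. We have $W'\subset F'$.} Let $D\subset W'$ be a small disc on which only the coordinate $y_1$ varies. Suppose that $D$ meets $F'$ but is not contained in it. Choose a component of $D\cap F'$ and a boundary point $\zeta\in D\setminus F'$ of this component. Let $T$ be the connected component of
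\[
F'\cap\{y_2=y_2(\zeta),\dots,y_f=y_f(\zeta)\}
\]
which contains it. This is a closed smooth curve in $U$. The function
\[
h=\frac{P(y(\zeta),z)}{(z-z(\zeta))(y_1-y_1(\zeta))}
\]
is holomorphic on $T$, since its only pole on the corresponding curve in $W$ is a simple one at $\zeta$. It has polynomial growth in $y_1$, of degree bounded in terms of $P$. Therefore
\[
\int_T|h|\,(1+|y|^2)^{-N}|dy_1|^2<\infty.
\]
Apply Proposition \ref{PE} on $U$ with $p=1$, $\nu=(1+|y|^2)^{-N}|\Omega|^2$ and
\[
a=(w,\ y_2-y_2(\zeta),\dots,y_f-y_f(\zeta)).
\]
We obtain $H\in\mathcal H$ with $H|_T=h$. But $H|_{F'}$ is regular at $\zeta$, while $h$ is unbounded as we approach $\zeta$ in $T$. This is a contradiction.

The same argument applies to each coordinate $y_i$. So a small coordinate polydisc in $W'$ which meets $F'$ is contained in $F'$. Since $W'$ is connected, $W'\subset F'$. After removing a further hypersurface, $W'$ is an affine Zariski open subset of the given model $\overline F$.
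\end{proof}

\section{The Existence of Rational Curves}

In this section $M$ need not be pseudoconvex. The idea is that positivity of the canonical bundle of $\overline F$ would let us extend too many sections from $F$ to $M$.

The coordinates $x$ make $U_0=\{\sigma_0\neq0,\ dx_1\wedge\dots\wedge dx_n\neq0\}$ an unramified Riemann domain over $\C^n$. Let $X$ be its envelope of holomorphy, which is Stein by Oka's theorem. For $s\in R_m$ write
\[
s=\hat s\,\Big(\frac{\partial}{\partial x_1}\wedge\dots\wedge\frac{\partial}{\partial x_n}\Big)^m.
\]
The function $\hat s$ extends to $X$, and $\hat\sigma_0$ has no zeros on $X$. By Lemma \ref{L22}(a), the map $U_0\to X$ is injective. For a weight $u=\sum t_i\log|V_i|^2$ put $\hat u=\sum t_i\log|\hat V_i|^2$. This function is plurisubharmonic on $X$. If $u$ has degree $l+1$ and $s$ is a section of $lL$, then on $U_0$ we have
\begin{equation}\label{hat}
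|s|^2e^{-u}dV=|\hat s|^2e^{-\hat u}|dx|^2,
\end{equation}
up to a constant factor.

Suppose $b\geq1$, and let $\fa\subset R_m$ and $j$ be as in Proposition \ref{PF}(c). Taking powers, we may assume that $m_0$ divides $m$. Put
\[
a=\hat\fa/\hat\sigma_0^{\,m/m_0},\qquad\kappa=(b+1)m/j\leq\epsilon.
\]
Let $\hat F$ be the component of $\{a=0\}\subset X$ through $q$. It agrees with $F$ near $q$, so the elements of $\C(F)$ define a meromorphic map $\hat F\dashrightarrow\overline F$. Remove from $X$ a hypersurface not containing $\hat F$, so that the remaining part $Y$ of $\hat F$ has three properties: it is smooth, it is cut out by $a$ with order $j$, and $Y\to\overline F$ is a local biholomorphism. We will shrink $Y$ in the same way when needed. It always remains Stein.

Let $\mu$ be the volume form on $Y$ induced by $|\hat\sigma_0|^{-2\kappa/m_0}|dx|^2$. By Proposition \ref{PE}, $\Ric\mu\geq0$. If $b=0$, take $\hat F=X$, $\kappa=0$ and $\mu=|dx|^2$.

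\begin{lemma}\label{L51}
Let $u$ be a weight of degree $l+1-\kappa$ with $\hat u\not\equiv-\infty$ on $Y$. If $g\in\mathcal O(Y)$ and $\int_Y|g|^2e^{-\hat u}\mu<\infty$, then $g=\hat s|_Y$ for some $s\in R_l$.
\end{lemma}

\begin{proof}
If $b=0$, this is Lemma \ref{L21} together with \eqref{hat}. Otherwise remove a further hypersurface so that $\hat u$ is smooth. Apply Proposition \ref{PE} with $p=2$ and $\nu=e^{-\hat u}|\hat\sigma_0|^{-2\kappa/m_0}|dx|^2$. The extension $G$ satisfies
\[
\int|G|^2e^{-\hat u}\big(|\hat\sigma_0|^{2m/m_0}+|\hat\fa|^2\big)^{-(b+1)/j}|dx|^2<\infty.
\]
The total weight in this integral has degree $l+1$. So $G$ extends to all of $X$. By \eqref{hat} and Lemma \ref{L21}, it equals $\hat s$ for some $s\in R_l$.
\end{proof}

Let $V\subset R_m$ be a finite family which does not vanish identically on $F$. Choose the smooth model $\overline F$ so that $V$ defines a morphism from it to a projective space. Let $A_V$ be $\frac1m$ times the pullback of the hyperplane class. This class is nef. The class $2\pi A_V$ is represented by a semipositive form $\omega_V$, which is $\frac1m$ times the pullback of the Fubini--Study form. Away from the zeros of $V$,
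\begin{equation}\label{omV}
\omega_V=\rho+\tfrac1m\ddb\log|V|^2\ \text{ on }F,\qquad
\omega_V=\tfrac1m\ddb\log|\hat V|^2\ \text{ on }Y.
\end{equation}

\begin{proposition}\label{PK}
If $A_V$ is big and $0<\lambda<1-\kappa$, then $K_{\overline F}+\lambda A_V$ is not pseudoeffective.
\end{proposition}

\begin{proof}
Suppose that it is. Increase $\lambda$ slightly to a rational number. Then $K_{\overline F}+\lambda A_V$ is big, so some multiple $e(K_{\overline F}+\lambda A_V)$ has a nonzero section $\eta$. Using the Fubini--Study metric on $A_V$, we regard $\beta=|\eta|^{2/e}$ as a continuous volume form on $\overline F$. Off the zeros of $\eta$ it satisfies $\Ric\beta=\lambda\omega_V$. We pull it back to $Y$. Put
\[
u_0=\frac\lambda m\log|V|^2+\frac{1-\kappa-\lambda}{m_0}\log|\sigma|^2,\qquad
\varphi=\log\frac{\beta}{e^{-\hat u_0}\mu}.
\]
After shrinking $Y$, the function $\varphi$ is smooth. By \eqref{omV},
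\[
\ddb\varphi=\Ric\mu+\ddb\hat u_0-\lambda\omega_V\geq\frac{1-\kappa-\lambda}{m_0}\ddb\log(1+|x|^2)>0.
\]

Embed $\overline F$ in a projective space, with homogeneous coordinates $t$ and Fubini--Study form $\omega_0$. Choose $N$ such that $N\omega_0+\Ric(\omega_0^f)\geq2f\omega_0$. Since the ratios of the $t_i$ lie in $\C(F)$, the embedding is given by a finite family in some $R_{l_0}$. Let $W_0\subset R_l$ be its $N$-th power, where $l=Nl_0$. Shrink $Y$ so that $|\hat W_0|>0$ on $Y$. For $k\geq1$ define the Hilbert space
\[
H_k=\Big\{g\in\mathcal O(Y):\int_Y|g|^2|\hat W_0|^{-2}e^{-k\varphi}\omega_0^f<\infty\Big\}.
\]
We need two facts about these spaces.

First, $\dim H_k\to\infty$. Indeed, $Y$ is Stein and $\varphi$ is strictly plurisubharmonic. So H\"ormander's estimate shows that $H_k$ separates any given finite set of points when $k$ is large.

Second, every orthonormal basis $\{g_i\}$ of $H_k$ satisfies
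\begin{equation}\label{berg}
\sum_i|g_i|^2\geq c\,e^{k\varphi}|\hat W_0|^2\quad\text{on }Y,
\end{equation}
for some $c>0$. To see this, fix $\zeta\in Y$. Let $t_\zeta$ be an orthonormal basis of the linear forms in $t$ which vanish at the image of $\zeta$. The function $\Psi=f\log(|t_\zeta|^2/|t|^2)$ is nonpositive, and $\ddb\Psi\geq-f\omega_0$. Its poles on $Y$ form a discrete set. Apply Proposition \ref{POT} with $\delta=1$ and the volume form $|\hat W_0|^{-2}e^{-k\varphi}\omega_0^f$. Prescribe the value $1$ at $\zeta$ and the value $0$ at the other poles. The extension has squared norm at most $C|\hat W_0(\zeta)|^{-2}e^{-k\varphi(\zeta)}$, with $C$ independent of $\zeta$. This proves \eqref{berg}.

We now construct finite families $W_k\subset R_l$, with $l$ fixed, such that
\begin{equation}\label{ind}
|\hat W_k|^2\geq c_k\,e^{k\varphi}|\hat W_0|^2\quad\text{on }Y,\qquad c_k>0.
\end{equation}
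The case $k=0$ is given. Assume \eqref{ind} for $k$, and let $g\in H_{k+1}$. The weight $u=\log|W_k|^2+u_0$ has degree $l+1-\kappa$. Since $e^{-\hat u_0}\mu=e^{-\varphi}\beta$ and $\beta\leq C\omega_0^f$, we have
\[
\int_Y|g|^2e^{-\hat u}\mu\leq C\int_Y|g|^2|\hat W_0|^{-2}e^{-(k+1)\varphi}\omega_0^f<\infty.
\]
By Lemma \ref{L51}, $g$ is the restriction of an element of $R_l$. Hence
\begin{equation}\label{dimH}
\dim H_{k+1}\leq\dim R_l|_F<\infty.
\end{equation}
Let $W_{k+1}$ consist of extensions of an orthonormal basis of $H_{k+1}$. By \eqref{berg} it satisfies \eqref{ind}, and the induction continues. So \eqref{dimH} holds for every $k$. This contradicts $\dim H_k\to\infty$.
\end{proof}

To pass from Proposition \ref{PK} to rational curves, we use two theorems on a projective manifold $Z$ of dimension $f$.

By Boucksom--Demailly--P\u aun--Peternell (\cite{bdpp}), a divisor class which is not pseudoeffective is negative on the irreducible curves of some covering family.

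By Miyaoka--Mori (\cite{mm}, \cite[Theorem II.5.8]{ko}), if $D$ is a nef $\mathbb R$-divisor and $\Gamma$ is an irreducible curve with $K_Z\cdot\Gamma<0$, then every point of $\Gamma$ lies on a rational curve $C$ with
\[
D\cdot C\leq2f\,\frac{D\cdot\Gamma}{-K_Z\cdot\Gamma}.
\]

Together they give the following statement. \emph{If $D$ is nef and $K_Z+D$ is not pseudoeffective, then a general point of $Z$ lies on a rational curve $C$ with $D\cdot C\leq2f$.}

\begin{proof}[Proof of Theorem \ref{TA}]
We take the foliation of Proposition \ref{PF}. Fix a smooth projective model $\overline F$ of $\C(F)$, and a family $V_0\subset R_{l_0}$ which defines a projective embedding of it. Let $F^\circ\subset\overline F$ be the open set given by Lemma \ref{L41}. If $M$ is weakly pseudoconvex, use instead the one given by Proposition \ref{PZ}.

Let $V_m$ be as in Lemma \ref{L22}(c), and put $u_m=\frac1m\log|V_m|^2$. For each large $m$, choose a smooth model $\overline F_m\to\overline F$ on which $V_m$ defines a morphism. On $\overline F_m$ consider the nef class
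\[
D_m=(1-3\epsilon)A_{V_m}+\epsilon A_{V_0}.
\]
It equals $(1-2\epsilon)A_V$, where $V$ is a suitable product of powers of $V_m$ and $V_0$. The class $A_V$ is big, and $1-2\epsilon<1-\kappa$. By Proposition \ref{PK}, $K_{\overline F_m}+D_m$ is not pseudoeffective. So a general point of $\overline F_m$ lies on a rational curve $C_m$ with
\begin{equation}\label{deg}
(1-3\epsilon)A_{V_m}\cdot C_m+\epsilon A_{V_0}\cdot C_m\leq2f.
\end{equation}
In particular $\overline F$ is uniruled.

Next we prove (ii). Let $p\in F^\circ$. Choose the curves $C_m$ through general points $p_m\to p$, and view them in $\overline F$. By \eqref{deg} they have bounded degree. So a subsequence converges to an effective cycle. This cycle contains $p$, and all its components are rational curves. Let $\overline C$ be a component through $p$.

Let $\chi$ be a smooth function with compact support in $F^\circ$ and $0\leq\chi\leq1$. By \eqref{omV} and \eqref{deg},
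\[
\int_{C_m}\chi\rho=\int_{C_m}\chi\,\omega_{V_m}-\int_{C_m}u_m\ddb\chi\leq2\pi\,\frac{2f}{1-3\epsilon}+o(1).
\]
Here we used that $u_m\to0$ locally uniformly and that the $C_m$ have bounded degree. Since $1-3\epsilon=\frac{2n}{2n+1}$, we obtain
\[
\int_{\overline C\cap F^\circ}\rho\leq2\pi(2n+1).
\]

The set $\overline C\cap F^\circ$ is defined in $F^\circ$ by the vanishing of rational functions, which are meromorphic on $F$. So its closure in $M$ is an analytic curve. Let $C$ be an irreducible component of this closure through $p$. The normalization of $C$ maps holomorphically to the normalization $\PP^1$ of $\overline C$. This map is injective outside a discrete set, hence injective. Thus $C$ is planar, and (ii) follows. If $M$ is weakly pseudoconvex, then $\overline C\setminus F^\circ$ is finite by Proposition \ref{PZ}. So $C$ is rational, and (iii) follows.

For (i), it remains to bound the volume. The family $V_m^{l_0}V_0^m\subset R_{2ml_0}$ defines a birational map on $\overline F_m$. The image has degree $(ml_0)^f(A_{V_m}+A_{V_0})^f$. Its Hilbert function at $k$ is at most $C(2ml_0k)^f$, by Proposition \ref{PF}(a). Hence
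\[
A_{V_m}^f\leq(A_{V_m}+A_{V_0})^f\leq2^ff!\,C.
\]
Since $u_m\to0$ locally uniformly, $\omega_{V_m}^f\to\rho^f$ weakly on $F^\circ$. Therefore
\[
\int_F\rho^f\leq\liminf_{m\to\infty}\,(2\pi)^fA_{V_m}^f<\infty.
\]
The other assertions of (i) are contained in Lemma \ref{L41}.
\end{proof}

\appendix
\section{}

We prove the extension inequality of Section 2. The passage from $p=2$ to $p=1$ follows \cite{bp}.

\begin{proof}[Proof of Proposition \ref{PE}]
The function $|A(y,\xi)|^2$ is plurisubharmonic and invariant under $\xi\mapsto e^{\sqrt{-1}\,t}\xi$. By Berndtsson's complex version of Pr\'ekopa's theorem (\cite{be}), the function
\[
y\longmapsto-\log\int_{\C^b}e^{-|A(y,\xi)|^2}|d\xi|^2
\]
is plurisubharmonic. Hence $\Ric\nu_Y\geq0$.

Let $p=2$. The zero set of $a$ is the disjoint union of $Y$ and a closed analytic set $Y'$. Choose a holomorphic function on $X$ equal to $1$ on $Y$ and to $0$ on $Y'$, and remove its zero set from $X$. Put
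\[
\Psi=\frac bj\log\frac{|a|^2}{1+|a|^2},\qquad\nu'=(1+|a|^2)^{-(b+1)/j}\nu.
\]
Then $\Ric\nu'+t\ddb\Psi\geq0$ for $0\leq t\leq1+1/b$. By the homogeneity of $A$, the measure of Proposition \ref{POT} is a constant multiple of $\nu_Y$, the constant depending only on $b$ and $j$. Indeed, each of the two is a multiple of the volume of $\{|A|<1\}$ in the normal space. Apply Proposition \ref{POT} to $E=K_X^{-1}$, with the metric defined by $\nu'$. The extension is square integrable, so it extends across the hypersurface that we removed.

Let $p=1$, and let $X'\Subset X$ be a Stein open set. By Cartan's theorem, $g$ has a holomorphic extension to $X$. So the infimum $I$ of $\int_{X'}|G|\,\nu'$ over all extensions $G$ of $g|_{Y\cap X'}$ is finite. By Montel's theorem it is attained by some $G$. For $\delta>0$, the volume form $(|G|^2+\delta)^{-1/2}\nu$ has nonnegative Ricci form. The case $p=2$ on $X'$ gives an extension $G'$ with
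\[
\int_{X'}|G'|^2(|G|^2+\delta)^{-1/2}\nu'\leq C\int_Y|g|\,\nu_Y.
\]
By the Cauchy--Schwarz inequality,
\[
I^2\leq\Big(\int_{X'}|G'|\,\nu'\Big)^2\leq C\int_Y|g|\,\nu_Y\int_{X'}(|G|^2+\delta)^{1/2}\nu'.
\]
Letting $\delta\to0$ gives $I\leq C\int_Y|g|\,\nu_Y$, with $C$ independent of $X'$. Exhaust $X$ by such sets and pass to a limit.
\end{proof}

\end{document}
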